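\documentclass[a4paper,oneside,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calL}{{\mathcal L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Conformal invariance of the spin clusters of the planar four-state Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the critical four-state Potts model on $\bbZ^2$, we prove that the boundaries of the spin clusters converge to CLE(4), jointly with the loops of the random-cluster representation and to the same limit. We deduce that a spin interface converges to SLE(4), and that the one-arm exponent of spin clusters is $1/8$.
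\end{abstract}

\section{Introduction}

\subsection{Motivation}

The Potts model carries two families of random curves: the boundaries of its spin clusters, and the loops of its random-cluster (FK) representation. Every spin cluster is a union of FK clusters, but the two families may look very different on large scales. For the Ising model, they are described by SLE and CLE with parameters $3$ and $16/3$ respectively \cite{CDHKS14,BH19}.

The FK loops are now well understood. Building on \cite{ADHLM26a}, Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM26b} proved that for $q=4$ they converge to CLE(4), and deduced the conformal covariance of spin correlations. The preprint \cite{OAI26} treats Dobrushin interfaces and whole-plane loops for all $1\le q\le4$. For $q=4$, see also \cite{Che26} for critical exponents and \cite{CX26} for the magnetization field. These results do not describe the spin clusters.

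For $q<4$, K\"ohler-Schindler and Lehmkuehler \cite{KL25} showed how to pass from the scaling limit of FK clusters to that of spin clusters, using the continuum theory of Miller, Sheffield and Werner \cite{MSW17}. In that regime, large FK clusters touch each other, and spin clusters are formed by chains of them. Their work excludes $q=4$, where the limiting loops are disjoint and one must decide whether small clusters can build bridges between large ones. Physicists predict that spin and FK clusters have the same fractal dimensions at $q=4$ \cite{Van92,JS04,PS11}, and simulations of spin interfaces point to SLE(4), with logarithmic corrections \cite{FS19}.

In this paper, we show that there are no such bridges. This strengthens the main theorem of \cite{ADHLM26b} to a joint convergence of the FK loops and the spin loops.

\subsection{Definition of the models}

A \emph{discrete domain} of $\delta\bbZ^2$, or of its dual, is a finite connected subgraph $G=(V,E)$ whose bounded faces are faces of the lattice. Its \emph{boundary vertices} are those incident to the unbounded face. As in \cite{ADHLM26b}, we identify $G$ with the open set enclosed by the medial loop $\partial G$ that runs around it. Medial loops are rounded at their turns, so that they are simple and disjoint.

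The critical four-state Potts model on $G$ with \emph{free} boundary conditions gives $\sigma\in\{1,2,3,4\}^V$ a probability proportional to $3^{\#\{xy\in E:\,\sigma_x=\sigma_y\}}$. \emph{Monochromatic} boundary conditions are obtained by conditioning all boundary vertices to have spin $1$.

We associate two percolation configurations $\omega\le\eta$ with $\sigma$. An edge is open in $\eta$ if its endpoints have the same spin, so that the clusters of $\eta$ are the \emph{spin clusters}. Keeping each open edge of $\eta$ independently with probability $2/3$ gives $\omega$, whose clusters are the \emph{FK clusters}. This is the Edwards--Sokal coupling \cite{Gri06}. For free boundary conditions, the law of $\omega$ is the critical random-cluster measure
\[
\phi^0_G[\omega]\propto 2^{\#\text{open edges}}\,4^{\#\text{clusters}},
\]
and we declare all edges outside $E$ closed in $\omega$ and $\eta$. For monochromatic boundary conditions, we declare open in $\omega$ and $\eta$ all lattice edges that are not incident to a non-boundary vertex of $G$.

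For a configuration $\xi$, let $\xi^*$ be its dual, and let $\overline\xi$ be the family of medial loops separating $\xi$ from $\xi^*$. We orient each loop so that it is accompanied by a path of $\xi$ on its left and by a path of $\xi^*$ on its right. We call $\overline\omega$ the \emph{FK loops} and $\overline\eta$ the \emph{spin loops}. Note that $\eta^*\le\omega^*$.

\subsection{Conformal invariance of the spin loops}

We refer to \cite{She09,SW12} for the nested CLE(4) in a simply connected domain $\calD$. Its loops are simple, pairwise disjoint and contained in $\calD$. For any $\eps>0$, only finitely many loops of diameter at least $\eps$ meet or surround a given compact subset of $\calD$. When $\calD$ is a Jordan domain, there are finitely many such loops in total. We orient the loops alternately according to their nesting depth, the outermost ones being counterclockwise for free boundary conditions and clockwise for monochromatic ones.

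The distance between two oriented loops is the uniform distance, minimized over orientation-preserving parametrizations. For $A\subset\mathbb C$ and $\eps>0$, two families of loops are \emph{$(A,\eps)$-close} if there is a one-to-one pairing between some of their loops such that paired loops are at distance at most $\eps$, and every unpaired loop meeting $A$ has diameter at most $\eps$.

\begin{theorem}[CLE(4) convergence of spin loops]\label{thm:main}
Let $\calD$ be a bounded simply connected domain, and let $(\calD_\delta)$ be discrete domains of $\delta\bbZ^2$ converging to $\calD$ in the Carath\'eodory sense. Consider the critical four-state Potts model on $\calD_\delta$, with free or monochromatic boundary conditions. The pairs $(\sigma_\delta,\omega_\delta)$ can be coupled with a nested CLE(4) $\calL$ in $\calD$ so that, for every compact $A\subset\calD$ and every $\eps>0$, the following hold with probability tending to one.
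\begin{enumerate}
\item[(i)] Both $\overline\omega_\delta$ and $\overline\eta_\delta$ are $(A,\eps)$-close to $\calL$.
\item[(ii)] The pairings can be chosen so that, when an FK loop and a spin loop are paired with the same loop of $\calL$, the FK cluster on the left of the former is contained in the spin cluster on the left of the latter.
\end{enumerate}
If $\calD$ is a Jordan domain and the loops $\partial\calD_\delta$ converge to $\partial\calD$, one may take $A=\mathbb C$.
\end{theorem}

Thus a macroscopic spin cluster contains exactly one macroscopic FK cluster, and in the limit the two have the same outer boundary and the same holes. Since FK clusters receive independent uniform spins (except for the boundary cluster in the monochromatic case), this also describes the limit of the coloured picture. The compact set $A$ is needed in general, because Carath\'eodory convergence allows large parts of $\calD_\delta$ to be pinched off.

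The proof rests on two observations. First, a path of constant spin induces wired boundary conditions. Second, the convergence in \cite{ADHLM26b} holds for arbitrarily rough domains, and CLE(4) loops avoid the boundary. Hence large dual clusters do not touch a wired boundary, whatever its shape. (That crossings should fail to touch unfavourable boundaries at $q=4$ was anticipated in \cite{DMT21}.) Together, these facts force the lowest spin crossing of a quad to be accompanied by an FK crossing.

We give two consequences. For the first, let $\calD$ be a Jordan domain with distinct boundary points $a,b$. Let $\calD_\delta$ be bounded by simple lattice circuits converging to $\partial\calD$, with marked vertices $a_\delta\to a$ and $b_\delta\to b$. Fix the spins to be $1$ on the clockwise arc from $a_\delta$ to $b_\delta$, declare the edges of this arc open, and leave all other spins free. The \emph{spin interface} is the part of the outer loop of the spin cluster of this arc that runs from $a_\delta$ to $b_\delta$.

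\begin{corollary}[SLE(4) convergence of the spin interface]\label{cor:sle}
The spin interface converges in law, for the uniform distance modulo parametrization, to chordal SLE(4) in $\calD$ from $a$ to $b$.
\end{corollary}

For the second, let $\mu$ be the critical Potts measure on $\bbZ^2$, which is unique by \cite{DST17}, and set $\Lambda_n:=[-n,n]^2$.

\begin{corollary}[One-arm exponent of spin clusters]\label{cor:arm}
As $n$ tends to infinity,
\[
\mu[\text{the spin cluster of $0$ reaches }\partial\Lambda_n]=n^{-1/8+o(1)}.
\]
\end{corollary}

This is the exponent corresponding to the predicted dimension $15/8$.

Two related questions are not settled here. If each FK cluster is coloured red with probability $r$, a sharp transition is expected at $r=1/2$ \cite{KL25}. By inclusion, Theorem~\ref{thm:main} shows that red clusters do not join macroscopic FK clusters when $r\le1/4$. Our argument does not cover $1/4<r\le1/2$, because a red path then no longer induces wired boundary conditions. For a similar reason, we do not identify the limit in Corollary~\ref{cor:sle} when the spins on the free arc are restricted to $\{2,3,4\}$.

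\section{Proof of Theorem~\ref{thm:main}}

We first collect what is needed about FK loops. We then compare spin crossings with FK crossings. Finally, a deterministic argument turns this comparison into the convergence of loops.

\subsection{Loops of the random-cluster model}

We use the FKG inequality, the domain Markov property, the comparison between boundary conditions and self-duality without further comment; see \cite{Gri06}. We also use the following consequence of the RSW theory of \cite{DST17}.

\medskip\noindent
\textbf{(RSW)} \emph{For every annulus bounded by two disjoint Jordan curves, there is $c>0$ such that, for $\delta$ small and any boundary conditions on the annulus, each of $\omega$ and $\omega^*$ contains a circuit separating the two curves with probability at least $c$. In the full plane, a ball of radius $r\ge\delta$ is connected to distance $R$ with probability at most $C(r/R)^{c'}$, for universal $C,c'>0$.}
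\medskip

For a finite set of vertices $U$, let $E(U)$ be the set of edges with an endpoint in $U$. Call their endpoints outside $U$ the \emph{outer vertices} of $U$. Let $\phi^1_U$ be the random-cluster measure on $E(U)$ with all outer vertices wired. Suppose that the edges of $E(U)$ belong to the domain and that no spin of $U$ is fixed. Then, given the spins outside $U$, the law of $\omega$ on $E(U)$ is
\begin{equation}\label{eq:markov}
\phi^1_U[\,\cdot\mid N],
\end{equation}
where $N$ is the decreasing event that no open path of $E(U)$ joins two outer vertices with different spins.

Our main input is \cite[Theorem~1.2]{ADHLM26b}. We state only the part concerning compact subsets of the domain, which is all that we use.

\begin{theorem}[CLE(4) convergence of FK loops \cite{ADHLM26b}]\label{thm:fk}
Let $\calD_\delta$ converge to a bounded simply connected domain $\calD$ in the Carath\'eodory sense. One can couple $\omega_\delta\sim\phi^0_{\calD_\delta}$ with a nested CLE(4) $\calL$ in $\calD$ so that, for every compact $A\subset\calD$ and $\eps>0$, the following holds with probability tending to one. Every loop of $\overline\omega_\delta$ or $\calL$ of diameter at least $\eps$ that meets $A$ or surrounds a point of $A$ is, up to orientation, within distance $\eps$ of a loop of the other family.
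\end{theorem}

No regularity of the boundary is assumed in this theorem. By compactness, it therefore yields an estimate that is uniform in the domain.

\begin{lemma}[Loops avoid every boundary]\label{lem:avoid}
Let $T$ be a compact connected set, let $\rho,\eps>0$, and write $T^\rho$ for the closed $\rho$-neighbourhood of $T$. There is $\theta>0$ such that, for $\delta<\theta$ and every discrete domain $G$ of $\delta\bbZ^2$ or its dual with $T^{2\rho}\subset G\subset B(0,1/\rho)$,
\[
\phi^0_G\big[\text{some loop meets or surrounds a point of $T^\rho$, and comes within $\theta$ of $\partial G$}\big]\le\eps .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $G_n$ with $\theta_n\to0$ and $\delta_n\to0$. Along a subsequence, $G_n$ converges in the Carath\'eodory sense, seen from a point of $T$, to a bounded simply connected domain $\calD\supset T^\rho$. A loop as in the statement has diameter at least $\rho/2$ for $n$ large. By Theorem~\ref{thm:fk}, with probability tending to one it is close to one of finitely many loops of $\calL$. With probability at least $1-\eps/2$, these loops lie in a deterministic compact subset of $\calD$. A fixed neighbourhood of this compact set is contained in $G_n$ for $n$ large, which is a contradiction.
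\end{proof}

Theorem~\ref{thm:fk} does not keep track of multiplicities or orientations. The next lemma adds them.

\begin{lemma}\label{lem:mult}
In the setting of Theorem~\ref{thm:main}, there is a coupling in which, for every compact $A\subset\calD$ and $\eps>0$, the family $\overline\omega_\delta$ is $(A,\eps)$-close to $\calL$ with probability tending to one.
\end{lemma}

\begin{proof}
For monochromatic boundary conditions, consider the graph of dual edges that are not forced to be closed. Its components are discrete domains, on each of which $\omega_\delta^*$ has the free law, and the component containing a given point of $\calD$ converges to $\calD$. Hence Theorem~\ref{thm:fk} applies for both boundary conditions.

Fix a ball $B$ with closure in $\calD$, and let $\ell_1,\ell_2,\dots$ be the FK loops surrounding $B$, listed from the outside in. They stay in a compact subset of $\calD$ with high probability by Theorem~\ref{thm:fk}, and their number is tight by (RSW). Given $\ell_k$ and the configuration outside it, $\ell_{k+1}$ is a loop of a free configuration, primal or dual, in a discrete domain enclosed by $\ell_k$. This domain contains $B$ up to an error of order $\delta$. By Lemma~\ref{lem:avoid}, the gap between $\ell_k$ and $\ell_{k+1}$ is bounded away from zero in probability.

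Two FK loops approximating the same loop of $\calL$ would surround a common ball and have a vanishing gap. So, with probability tending to one, a given loop of $\calL$ has a single approximation. The loop and its approximation then have the same nesting depth, and hence the same orientation.
\end{proof}

\subsection{Crossings by spin clusters}

A \emph{quad} is the image $Q$ of a square under an orientation-preserving continuous injection. It has left, bottom, right and top sides. A \emph{crossing} is a curve in $Q$ from the left side to the right side. It is \emph{$\eps$-central} if it stays at distance at least $\eps$ from the top and the bottom. An \emph{$\eps$-near crossing} is a curve in $Q$ that starts within $\eps$ of the left side and ends within $\eps$ of the right side. Arcs of loops are always taken with their orientation.

\begin{proposition}[Spin crossings force FK crossings]\label{prop:cross}
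In the setting of Theorem~\ref{thm:main}, fix a quad $Q\subset\calD$ and $\eps>0$. The probabilities of the following events tend to zero:
\begin{enumerate}
\item[(a)] $\eta_\delta$ contains an $\eps$-central crossing, but $\omega_\delta$ contains no $\eps$-near crossing;
\item[(b)] a spin loop contains an $\eps$-central crossing, but no FK loop contains an $\eps$-near crossing.
\end{enumerate}
For free boundary conditions, the statement on (a) also holds for a quad $Q\not\subset\calD$ with the following property.
\begin{enumerate}
\item[(H)] Given a compact subset of the interior of $Q$, for $\delta$ small each of its points outside $\calD_\delta$ can be joined to the bottom of $Q$ within $Q\setminus\calD_\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $\delta$ from the notation and assume that it is small. Choose a parametrization $\Phi:[-10,10]^2\to Q$ such that:
\begin{itemize}
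\item all $\eps$-central crossings lie in the band $B:=\Phi([-10,10]\times[-1,1])$;
\item the sets $\Phi(\{x\le-2\})$ and $\Phi(\{x\ge2\})$ lie within $\eps$ of the left and right sides, respectively.
\end{itemize}
Write $Q_t:=\Phi([-t,t]^2)$, and let $T$ be the top side of $Q_3$. Constants below depend only on $\Phi$.

\medskip\noindent
\emph{Step 1: exploring the lowest crossing.}
In case (a), let $\Gamma$ be the lowest crossing of $B$ by $\eta$. In case (b), let $\alpha$ be the lowest arc of a spin loop that crosses $B$ from left to right, and let $\Gamma$ be the path of $\eta$ accompanying $\alpha$ on its left. In both cases $\Gamma$ has constant spin, say $1$, and runs across the whole band, up to an error of order $\delta$.

Let $U$ be the set of vertices that can be reached from the vertices next to $T$ by a lattice path with vertices in $Q_9\setminus\Gamma$. Every outer vertex of $U$ lies on $\Gamma$ or outside $Q_9$. Apart from their endpoints on $\Gamma$, the edges of $E(U)$ lie strictly above the explored crossing. This has two consequences. First, these edges belong to $\calD_\delta$; when $Q\not\subset\calD$, this follows from (H). Second, the event that the explored crossing takes a given value is determined by the spins outside the corresponding set $U$.

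Condition on the explored crossing and on the spins outside $U$. By \eqref{eq:markov}, the law of $\omega$ on $E(U)$ is then $\psi:=\phi^1_U[\,\cdot\mid N]$.

Let $\mathcal A$ be the event that some path of $\omega^*$, all of whose faces meet $Q_3$, joins a face meeting $T$ to a face having a corner outside $U$. Stopping the path at the first such face shows that $\mathcal A$ depends only on the set $E_0$ of edges of $E(U)$ that meet $Q_4$.

Both events in the statement imply $\mathcal A$. In case (a), $\omega$ does not cross $Q_3$ from left to right, so $\omega^*$ joins $T$ to the bottom of $Q_3$, which lies below $\Gamma$. In case (b), the dual path on the right of $\alpha$ is open in $\omega^*$ and crosses $Q_3$, and each of its faces has a corner on $\Gamma$. If $\mathcal A$ fails, the dual cluster of this path among the faces meeting $Q_3$ does not reach $T$. The upper boundary of this cluster then contains an arc of an FK loop from $\Phi(\{x\le-2\})$ to $\Phi(\{x\ge2\})$, with the dual on its right. This arc is an $\eps$-near crossing.

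It remains to show that $\psi[\mathcal A]\to0$, uniformly in the conditioning.

\medskip\noindent
\emph{Step 2: shielding from the other spins.}
Let $\widetilde\omega$ be equal to $\omega$ on $E(U)$ and open elsewhere. Let $\mathcal S$ be the event that $\widetilde\omega$ contains a circuit in $Q_6\setminus Q_5$ surrounding $Q_5$. We claim that
\begin{equation}\label{eq:shield}
\psi[\mathcal S\mid\omega_{|E_0}]\ge c>0 .
\end{equation}
Let $W_1$ be the union of the clusters, in $E(U)$, of the outer vertices with spin $1$. Let $W_2$ be the union of the clusters of the other outer vertices, all of which lie outside $Q_9$. The sets $W_1$ and $W_2$ are disjoint.

Condition first on $\omega_{|E_0}$ and on the states of all edges incident to $W_1$. The remaining edges follow a random-cluster measure conditioned on a decreasing event. In the annulus $Q_8\setminus Q_7$, none of them is incident to a wired vertex. By the FKG inequality and (RSW), with probability bounded below no open path of remaining edges crosses this annulus. In that case $W_2\cap Q_7=\emptyset$.

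Now condition instead on $\omega_{|E_0}$ and on the states of all edges incident to $W_2$, and assume that $W_2\cap Q_7=\emptyset$. The event $N$ no longer constrains the remaining edges. They follow a random-cluster measure in which the outer vertices lying on $\Gamma$ are wired together. Therefore, in $Q_6\setminus Q_5$, the configuration $\widetilde\omega$ dominates the free measure of that annulus. By (RSW), $\mathcal S$ occurs with probability bounded below. This proves \eqref{eq:shield}.

\medskip\noindent
\emph{Step 3: dual paths do not reach a wired boundary.}
On $\mathcal S$, let $\mathcal C$ be the outermost circuit realizing this event. It meets $\Gamma$, and each of its vertices in $U$ is joined to $\Gamma$ by open edges of $\mathcal C$. Let $U'\subset U$ be the set of vertices that can be reached from the vertices next to $T$ without visiting $\Gamma\cup\mathcal C$. All outer vertices of $U'$ belong to $W_1$. Hence, given $\mathcal C$ and the edges outside $E(U')$, the law of $\omega$ on $E(U')$ is $\phi^1_{U'}$.

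Let $H$ be the graph formed by the duals of the edges of $E(U')$. The outer vertices of $U'$ lie in the connected set $\Gamma\cup\mathcal C$, so the complement of $U'$ in the lattice is connected. Thus $H$ is a discrete domain of the dual lattice, and $\omega^*$ has law $\phi^0_H$ on it. Moreover, $H$ contains a fixed neighbourhood of $T$ and is contained in $Q$.

On $\mathcal A$, stop the dual path at the first face having a corner outside $U'$. This face is a boundary vertex of $H$. So a cluster of $\omega^*$ in $H$ comes within $\delta$ of both $T$ and $\partial H$. By Lemma~\ref{lem:avoid}, applied to the outer loop of this cluster, the probability of this tends to zero uniformly in $H$. With \eqref{eq:shield}, we get
\[
\psi[\mathcal A]\le c^{-1}\psi[\mathcal A\cap\mathcal S]\longrightarrow0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Take the coupling of Lemma~\ref{lem:mult}, and sample $\sigma_\delta$ given $\omega_\delta$. We first treat compact sets $A$. It suffices to show that every sequence of meshes has a subsequence along which the conclusion holds almost surely for $\delta$ small. By the Borel--Cantelli lemma, we may choose the subsequence so that the following hold almost surely.
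\begin{enumerate}
\item[(C1)] Every $\gamma\in\calL$ is the limit of FK loops $\gamma_\delta$. Given a compact $A\subset\calD$ and $c>0$, there is a finite subset of $\calL$ such that, for $\delta$ small, every FK loop of diameter at least $c$ meeting $A$ is of the form $\gamma_\delta$ with $\gamma$ in this subset.
\item[(C2)] For every quad $Q\subset\calD$ and every $\eps>0$, the events (a) and (b) of Proposition~\ref{prop:cross} fail for $\delta$ small.
\end{enumerate}
To obtain (C2), apply the proposition to a countable dense family of parametrized quads and to rational $\eps$. Any quad $Q$ contains a quad $Q'$ of this family whose parametrization is as close as we like to that of $Q$. An $\eps$-central crossing of $Q$ then contains an $\eps/2$-central crossing of $Q'$, and an $\eps/2$-near crossing of $Q'$ is an $\eps$-near crossing of $Q$.

Combining (C1) and (C2), and letting the parameter of the near crossing tend to zero, we obtain one more property.
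\begin{enumerate}
\item[(C3)] If, for some $\eps>0$ and infinitely many $\delta$, a spin loop contains an $\eps$-central crossing of a quad $Q\subset\calD$, then some loop of $\calL$ contains a crossing of $Q$.
\end{enumerate}
Steps 1 to 3 below are deterministic.

For $\gamma\in\calL$, the Schoenflies theorem provides orientation-preserving coordinates $(x,y)\in\mathbb R/\bbZ\times[-1,1]$ on a compact neighbourhood of $\gamma$ in $\calD$, in which $\gamma$ is the circle $\{y=0\}$ run in the direction of increasing $x$. The left side of $\gamma$ is then $\{y>0\}$.

\medskip\noindent
\emph{Step 1: spin clusters do not escape from a loop of $\calL$.}
Fix $\gamma\in\calL$. We begin with a statement on FK clusters.
\begin{enumerate}
\item[(E1)] For every $c>0$, there is $\theta>0$ such that, for $\delta$ small, $\{|y|\le\theta\}$ meets no path of diameter at least $c$ that is either a path of $\omega_\delta$ on the right of $\gamma_\delta$, or a path of $\omega_\delta^*$ on its left.
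\end{enumerate}
Indeed, the cluster of such a path is separated from $\gamma_\delta$ by one of its own boundary loops $\lambda\ne\gamma_\delta$. The loop $\lambda$ surrounds either the cluster or $\gamma_\delta$, so its diameter is bounded below. It also meets the connected set $\{|y|\le\theta\}$. By (C1), it approximates one of finitely many loops of $\calL\setminus\{\gamma\}$. These are disjoint from $\gamma$, which is a contradiction for $\theta$ small.

We now transfer this to spin clusters.
\begin{enumerate}
\item[(E2)] For every $\eps\in(0,1/2)$, there is $\theta\in(0,\eps)$ such that, for $\delta$ small, no path of $\eta_\delta$ crosses the annulus $\{-\eps\le y\le-\theta\}$, and no path of $\eta_\delta^*$ crosses the annulus $\{\theta\le y\le\eps\}$.
\end{enumerate}
The second half follows from (E1), since $\eta_\delta^*\le\omega_\delta^*$. For the first half, we may decrease $\eps$. By (E1), choose $\eps$ so that, for $\delta$ small, no path of $\omega_\delta$ in $\{|y|\le2\eps\}$ on the right of $\gamma_\delta$ has an $x$-variation of $1/8$ or more. By (E1) again, choose $\theta<\eps/4$ so that, for $\delta$ small, no path of $\omega_\delta$ on the right of $\gamma_\delta$ joins $\{y=-2\theta\}$ to $\{y=-3\eps/4\}$.

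Suppose that $\eta_\delta$ crosses $\{-\eps\le y\le-\theta\}$ for infinitely many $\delta$. Follow the crossing from $\{y=-\theta\}$ until it reaches $\{y=-\eps\}$ or its $x$-coordinate has moved by $1/4$. Along a subsequence, the initial $x$-coordinate converges to some $x_0$, and the same alternative always occurs.
\begin{itemize}
\item In the first case, we have a central crossing, in the $y$-direction, of the quad $[x_0-\frac13,x_0+\frac13]\times[-\eps,-\theta]$. By (C2), this contradicts the choice of $\theta$.
\item In the second case, we have a central crossing, in the $x$-direction, of a fixed quad $I\times[-2\eps,-\theta/2]$ with $|I|=1/5$. By (C2), this contradicts the choice of $\eps$.
\end{itemize}
In both cases the quad lies on the right of $\gamma_\delta$ for $\delta$ small. This proves (E2).

\medskip\noindent
\emph{Step 2: macroscopic spin loops converge to loops of $\calL$.}
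Let $\alpha_\delta$ be spin loops, defined for infinitely many $\delta$, which meet a fixed compact subset of $\calD$ and have diameters bounded below. We show that a subsequence converges to a loop of $\calL$.

First, we show that a subsequence approaches some $\gamma\in\calL$. Choose points of $\alpha_\delta$ converging, along a subsequence, to some $z\in\calD$. Follow $\alpha_\delta$ from there until it leaves a small square $z+[-s,s]^2$, say through its right side. This gives central crossings of $Q:=z+[s/2,s]\times[-2s,2s]$. Along a subsequence, they converge in the Hausdorff sense to a continuum $S$.

Suppose that $S$ meets no loop of $\calL$. Let $X$ be the union of the finitely many minimal arcs of loops of $\calL$ that join the left and right sides of $Q$ within $Q$. Take a thin connected polygonal neighbourhood of $S$ in $Q$, disjoint from $X$. Add to it all components of its complement in $Q$, except the two containing the top and the bottom. The result is a quad $Q'\subset Q\setminus X$, whose left and right sides lie in those of $Q$, and which is crossed centrally by $\alpha_\delta$. By (C3), a loop of $\calL$ crosses $Q'$, contrary to the definition of $X$. So $S$ meets some $\gamma\in\calL$.

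Use the coordinates attached to this $\gamma$. The loop $\alpha_\delta$ has points converging to $\gamma$, and it is accompanied by a path of $\eta_\delta$ and a path of $\eta_\delta^*$. By (E2), for every $\eps>0$ it is contained in $\{|y|\le\eps\}$ for $\delta$ small.

Next, we rule out backtracking. Suppose that, for infinitely many $\delta$, the lift of $x$ to $\mathbb R$ decreases by a fixed positive amount along an arc of $\alpha_\delta$. Then there is an interval $I$ such that, for every $\eps>0$ and infinitely many $\delta$, the loop $\alpha_\delta$ crosses $I\times[-\eps,\eps]$ centrally in the direction of decreasing $x$. By (C3), some loop of $\calL$ crosses this quad in the same direction. It cannot be $\gamma$, because of the orientation. For $\eps$ small, it cannot be another loop either, since only finitely many are large enough and these are disjoint from $\gamma$. This is a contradiction.

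Hence the largest decrease of $x$ along $\alpha_\delta$ tends to zero. As $\alpha_\delta$ is a simple loop with diameter bounded below, it must wind exactly once around the annulus, in the positive direction. It follows that $\alpha_\delta\to\gamma$.

\medskip\noindent
\emph{Step 3: every loop of $\calL$ is the limit of exactly one spin loop.}
Fix $\gamma\in\calL$. Let $C_\delta$ be the FK cluster on the left of $\gamma_\delta$, and let $K_\delta$ be the spin cluster containing it. Fix a small $\eps>0$. By (E2), $K_\delta$ does not meet $\{y=-\eps\}$ for $\delta$ small. So one of its boundary loops, $\alpha_\delta$, separates it from $\{y=-2\eps\}$. Since $C_\delta$ runs along the whole of $\gamma_\delta$, the loop $\alpha_\delta$ meets every segment $\{x\}\times[-2\eps,\eps]$.

By Step 2, every subsequence of $(\alpha_\delta)$ has a further subsequence converging to a loop of $\calL$. This loop meets all these segments, so it equals $\gamma$ if $\eps$ was chosen small enough. Hence $\alpha_\delta\to\gamma$.

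Suppose that, along a subsequence, other spin loops $\alpha_\delta'\ne\alpha_\delta$ also converge to $\gamma$. Then $\alpha_\delta$ and $\alpha'_\delta$ are nested and have the same orientation. Orientations alternate along nested loops, so a spin loop of the opposite orientation lies between them. By Step 2, it converges to $\gamma$ as an oriented loop along a subsequence, which is impossible.

Now pair each of the finitely many relevant loops $\gamma\in\calL$ with $\gamma_\delta$ and with $\alpha_\delta$. By Step 2 and the uniqueness just proved, for $\delta$ small no spin loop of diameter larger than $\eps$ meeting $A$ is left unpaired. Since $C_\delta\subset K_\delta$, this proves (i) and (ii) for compact $A$.

\medskip\noindent
\emph{Step 4: the boundary of a Jordan domain.}
Assume that $\calD$ is a Jordan domain and that $\partial\calD_\delta\to\partial\calD$. Take coordinates $(x,y)$ as above around $\partial\calD$, with $\calD$ on the side $y>0$. It suffices to show that the probability of finding an FK loop or a spin loop of diameter at least $\eps$ inside $\{|y|\le\theta\}$ tends to zero, as $\delta\to0$ and then $\theta\to0$.

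For $\theta$ small, the two paths accompanying such a loop contain central crossings, in the $x$-direction, of a quad $I\times[-2\theta,2\theta]$. Here $I$ belongs to a finite family of intervals that depends on $\eps$ but not on $\theta$. A near crossing of this quad has diameter bounded below and meets the segment $\{x_I\}\times[-2\theta,2\theta]$, where $x_I$ is the midpoint of $I$. The diameter of this segment tends to zero with $\theta$. By comparison with the full plane and (RSW), a near crossing therefore has vanishing probability for $\omega_\delta$ under free boundary conditions, and for $\omega_\delta^*$ under monochromatic ones.

This settles the FK loops in both cases. It also settles the spin loops in the monochromatic case, since $\eta_\delta^*\le\omega_\delta^*$. In the free case, we conclude by Proposition~\ref{prop:cross}(a), once (H) is checked.

To do so, start from a point of the quad outside $\calD_\delta$, and move to the bottom along the segment on which $x$ is constant. If this segment meets $\partial\calD_\delta$, replace the part between its first and last visits by the short arc of $\partial\calD_\delta$ joining these two points. The diameter of this arc tends to zero uniformly, because $\partial\calD_\delta$ converges to a simple loop. The resulting curve avoids $\calD_\delta$. It stays in the quad for $\delta$ small, uniformly for starting points in a compact subset of the interior. \qed

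\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:sle}]
Here $\omega_\delta$ is the random-cluster model with Dobrushin boundary conditions. Let $C_\delta$ be the FK cluster of the wired arc, and let $\gamma_\delta$ be the part of its outer loop running from $a_\delta$ to $b_\delta$. We use the following result of \cite{OAI26}, which is needed nowhere else: for $q=4$, under uniform approximation of a marked Jordan boundary, the Dobrushin interface $\gamma_\delta$ converges in law, as a curve, to chordal SLE(4).

Couple the curves so that $\gamma_\delta\to\gamma$ almost surely. The limit $\gamma$ is simple and meets $\partial\calD$ only at $a$ and $b$. Together with the free arc, it bounds a Jordan domain $\calD'$.

Given $C_\delta$, the spins on the components of $\calD_\delta\setminus C_\delta$ are independent Potts models with free boundary conditions. Consider the components lying on the right of $\gamma_\delta$. They are discrete domains. Their boundary loops are obtained, up to errors of order $\delta$, by cutting the closed curve formed by $\gamma_\delta$ and the free arc at places where it comes within $O(\delta)$ of itself. This closed curve converges to the simple loop $\partial\calD'$. Hence one component $H_\delta$ satisfies $\partial H_\delta\to\partial\calD'$, while the largest diameter of the others tends to zero.

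Apply Theorem~\ref{thm:main} to $H_\delta$, with $A=\mathbb C$. Since CLE(4) loops avoid $\partial\calD'$, the largest diameter of a spin cluster of $H_\delta$ adjacent to $C_\delta$ tends to zero in probability.

On the right of $\gamma_\delta$, the spin cluster of the wired arc is therefore obtained from $C_\delta$ by attaching single edges and mutually non-adjacent clusters, all of vanishing diameter. By planarity, the spin interface visits vertices of $C_\delta$ in the same order as $\gamma_\delta$. Between two consecutive visits, it follows a single edge or a single attached cluster. The arcs of $\gamma_\delta$ that it skips have endpoints at vanishing distance, so they have vanishing diameter because $\gamma$ is simple. The distance between the spin interface and $\gamma_\delta$ thus tends to zero in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arm}]
By \cite[Theorem~1.2]{Che26}, the FK cluster of $0$ reaches $\partial\Lambda_n$ with probability $n^{-1/8+o(1)}$. Since $\omega\le\eta$, this gives the lower bound.

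For the upper bound, fix a large integer $R$. Let $u_n$ be the probability, for monochromatic boundary conditions on $\Lambda_n$, that a path of spins $1$ joins $\Lambda_{n/R}$ to $\partial\Lambda_n$. A spin loop surrounding $\Lambda_{n/R}$ prevents this event. By Theorem~\ref{thm:main} in the square $(-1,1)^2$,
\begin{equation}\label{eq:un}
\limsup_{n\to\infty}u_n\le\mathbb P[\text{no loop of $\calL$ surrounds }\Lambda_{2/R}]\le R^{-1/8+o(1)}
\end{equation}
as $R\to\infty$. The last inequality follows from Koebe's theorem and from \cite{SSW09}, where it is shown that the conformal radius of the outermost CLE(4) loop around $0$ is at most $s$ with probability $s^{1/8+o(1)}$.

Among all choices of boundary spins on $\partial\Lambda_n$, the monochromatic one makes the set of spins $1$ stochastically largest. This is standard (see \cite{Hag99} for more general monotonicity results), and we recall the argument. By \eqref{eq:markov}, the two FK configurations have laws $\phi^1_U[\,\cdot\mid N]$ and $\phi^1_U$, where $U$ is the set of interior vertices of $\Lambda_n$. Explore the boundary cluster of the second configuration edge by edge. By the FKG inequality, the two can be coupled so that the first stays smaller. When the exploration ends, the unexplored edges have the same free law in both configurations, and we give their clusters the same spins. All explored vertices have spin $1$ in the monochromatic model, which proves the claim.

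Now reveal the spins in the annuli between $\Lambda_{R^{j-1}}$ and $\Lambda_{R^j}$ from the outside in. For $R^k\le n<R^{k+1}$, the claim gives
\[
\mu[\text{the spin cluster of $0$ reaches }\partial\Lambda_n]\le4\prod_{j=1}^k u_{R^j}.
\]
We conclude from \eqref{eq:un} by letting $n$, and then $R$, tend to infinity.
\end{proof}

\end{document}
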